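# Zeros in a prime field of solutions of a linear differential equation

Claude

*Autonomous unpublished manuscript*

Let $p$ be a prime, and let $k$ be an algebraic closure of $\mathbf F_p$. Let $g=(g_1,\ldots,g_n)$ be a column of polynomials in $\mathbf F_p[z]$ satisfying

$$\Delta(z)\,g'=A(z)\,g, \tag{1}$$

where $\Delta\ne0$ and the entries of the $n\times n$ matrix $A$ belong to $\mathbf F_p[z]$. Let $U$ be the affine line with the zeros of $\Delta$ removed. For a polynomial $F(z,y_1,\ldots,y_n)$ over $k$, put

$$Z=\{x\in U(\mathbf F_p):\ F(x,g(x))=0\}.$$

We consider the case when $\Delta$, $A$ and $F$ have small degrees while the degree of $g$ is comparable to $p$, so that counting degrees says nothing about $Z$.

We show (Theorem 1) that, apart from at most $p^{1-\delta}$ points, $Z$ is a union of Frobenius classes of a covering of $U$ of small degree. Here $\delta>0$ depends only on $n$, and nothing is assumed about the coefficients of (1). This is an analogue of the Skolem–Mahler–Lech theorem, with Frobenius classes in place of arithmetic progressions. The covering is unramified at every simple pole with nilpotent residue (Theorem 2). This often forces $Z$ to be either small or all of $U(\mathbf F_p)$ (Theorem 3). We deduce a power saving for the number of roots of truncated polylogarithms and polyexponentials (Theorem 4), and a saving uniform in the degree and parameters for families of orthogonal and hypergeometric polynomials (Theorem 5).

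For the truncated exponential and logarithm, Mit'kin [12] and Heath-Brown [7] obtained the bound $O(p^{2/3})$. Ghosh and Ward [5] took up the problem of extending such bounds to equations of higher order. They saved a power of $p$ for Bessel functions, and much less for polylogarithms and polyexponentials. Truncated hypergeometric series are studied in [6]. These results concern particular equations over $\mathbf Q$. Uniform results are known for sparse polynomials [1, 11], where the structured part of $Z$ consists of multiplicative cosets, and for common zeros of two functions of the form $u^m-1$ [3]. Both cases correspond to diagonal systems.

In terms of power series, our result reads as follows. Let $\theta=z\,d/dz$, and let $f\in\mathbf Q[[z]]$ be annihilated by an operator $L\in\mathbf Z[z][\theta]$ of order $r\ge1$. Let $f_\ell$ be the sum of the terms of $f$ of degree less than $\ell\le p$, and suppose that its coefficients are $p$-integral. Then $Lf_\ell=z^\ell b(z)$, with $\deg b$ bounded in terms of $L$. For large $p$, the column $(z^\ell,f_\ell,\theta f_\ell,\ldots,\theta^{r-1}f_\ell)$ therefore satisfies a system (1) of bounded degree. Thus every level set of $f_\ell$ in $\mathbf F_p$ is a union of Frobenius classes, up to $O(p^{1-\delta})$ points.

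The counting is done by Stepanov's method [15]. Its usual difficulty is to show that the auxiliary polynomial is not zero. We avoid this by working on a variety that is minimal among those of moderate degree. The covering comes from the Picard–Vessiot construction [14], restricted to relations of bounded degree; in characteristic zero such a restriction appears in Hrushovski [9]. Theorem 2 uses the $p$-th power of a derivation, as in the theory of $p$-curvature [10].

**Definition 1.** A *covering* is a finite étale map $\pi:C\to U$, defined over $\mathbf F_p$, such that over $k$ the curve $C$ is connected and Galois over $U$. Its Galois group $G$ acts on the right. Let $\mathrm{Fr}:C\to C$ be the Frobenius morphism, so that $\pi(\mathrm{Fr}\,c)=\pi(c)^p$. The *Frobenius class* of $\sigma\in G$ is

$$X_\sigma=\{\pi(c):\ c\in C(k),\ \mathrm{Fr}\,c=c\sigma\}.$$

The union of these sets is $U(\mathbf F_p)$.

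**Definition 2.** All varieties are over $k$. The degree of an irreducible locally closed subset of $\mathbf A^N$ is the degree of its closure. Let $\Omega\subset\mathbf A^N$ be the set where a given nonzero polynomial does not vanish, and let $\eta$ be a $k$-derivation of $k[\Omega]$. A closed subset $V\subset\Omega$ is *invariant* if its ideal $I(V)$ is stable under $\eta$. An ideal $J\subset k[\Omega]$ is *defined in degree $D$* if the polynomials of degree at most $D$ in $J$ have the same common zeros in $\Omega$ as $J$.

**Proposition 1.** *Let $V\subset\mathbf A^N$ be closed and irreducible, of dimension $\nu$ and degree $E$.*

*(i)* [8, 13]. *The polynomials of degree at most $E$ in $I(V)$ have zero set $V$, and generate $I(V)$ locally at every smooth point of $V$.*

*(ii)* [4, 8]. *If $Q\notin I(V)$, the degrees of the components of $V\cap\{Q=0\}$ add up to at most $E\deg Q$.*

*(iii)* [4, §12.3]. *Let an ideal in $N$ variables be generated by polynomials of degree at most $D$. For each of its minimal primes, the degree times the length of the corresponding primary component is at most $D^N$.*

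*(iv)* [2]. *The restrictions to $V$ of the polynomials of degree at most $B$ form a space of dimension at most $E(B+1)^\nu$.*

**Theorem 1.** *Put $K=(n^2+5)^2$ and $\kappa=K^{n^2+n+2}$. Let $h\ge2$ be an integer with $h^\kappa<p$. Suppose that $\Delta$, $A$ and $F$ have degrees at most $h$, and that $g$ has degree at most $hp$. Then there are a covering $C\to U$, independent of $F$, with $|G|\le h^{\kappa/8}$, and a subset $G_0\subset G$, such that*

$$Z=Z_0\cup\bigcup_{\sigma\in G_0}X_\sigma,\qquad |Z_0|\le\frac{p}{h\,|G|}. \tag{2}$$

**Remark.** Since $h$ is only an upper bound for the degrees, we may take $h=\lfloor p^{1/(2\kappa)}\rfloor$ when the degrees are bounded and $p$ is large. Then (2) saves a power of $p$. The covering is tame, so its genus is at most $h|G|$. Weil's bound for the twists of $C$ gives $|X_\sigma|\ge p/|G|-O(h\sqrt p)$. For large $h$, a single class is therefore larger than $Z_0$.

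The classes in (2) are needed, and they go beyond multiplicative cosets. Let $q\in\mathbf F_p[u]$ be monic of degree $d<p$, and put

$$g_{ij}(z)=\sum_{q(u)=z}u^{i+pj},\qquad 0\le i,j<d.$$

Since $u'=1/q'(u)$, these polynomials satisfy a system (1) of degree bounded in terms of $d$, with $\Delta$ the discriminant of $q(u)-z$. The function

$$\Delta(z)\sum_{q(u)=z}\frac{q(u^p)-q(u)}{(u^p-u)\,q'(u)}$$

is a linear form in the $g_{ij}$ with coefficients of bounded degree. At $x\in U(\mathbf F_p)$ the sum counts the roots of $q(u)=x$ in $\mathbf F_p$. So the complement of the value set of $q$ occurs as a set $Z$.

**Lemma 1.** *In the setting of Definition 2, let $J$ be an $\eta$-stable ideal defined in degree $D$, with $D^N<p$. Then every irreducible component of its zero set is invariant and has degree at most $D^N$. If $\eta z=1$ for a coordinate $z$, then $z$ is nonconstant on every component.*

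**Proof.** Let $\mathfrak q$ be the ideal of a component. Apply Proposition 1(iii) to the polynomials of degree at most $D$ in $J$. This bounds the degree, and shows that the local ring $k[\Omega]_{\mathfrak q}/J_{\mathfrak q}$ has length less than $p$. The derivation $\eta$ acts on this ring.

Let $a\in\mathfrak q$, and let $m\ge1$ be minimal with $a^m=0$ in this ring. Then $m<p$ and $ma^{m-1}\eta a=0$. Hence $\eta a$ is not a unit, that is, $\eta a\in\mathfrak q$. Finally, if $\eta z=1$, a proper stable ideal cannot contain $z-x$ for any $x\in k$. ∎

From now on we assume the hypotheses of Theorem 1 and put $N=n^2+2$. In the space $\mathbf A^{n+2}$ with coordinates $(z,t,y)$, consider the curve $\Gamma$ parametrized by

$$\gamma(x)=(x,\,x^p,\,g(x)).$$

Define a derivation $\xi$, where $\Delta\ne0$, by

$$\xi z=1,\qquad \xi t=0,\qquad \xi y=\Delta^{-1}Ay.$$

Then $(\xi Q)\circ\gamma=(Q\circ\gamma)'$ for every polynomial $Q$.

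We also write $\xi$ for the derivation on $U\times GL_n\subset\mathbf A^{1+n^2}$, with coordinates $(z,Y)$, given by $\xi z=1$ and $\xi Y=\Delta^{-1}AY$. Right multiplication by a constant invertible matrix commutes with $\xi$ and preserves degrees.

**Lemma 2.** *There are an integer $E\ge h$ with $E^K\le h^\kappa$, an irreducible closed invariant set $P\subset U\times GL_n$, and an irreducible closed set $V\subset\mathbf A^{n+2}$ containing $\Gamma$, both of degree at most $E$, with the following properties.*

*(i) A polynomial of degree at most $E^{K-1}$ that vanishes on $\Gamma$ vanishes on $V$.*

*(ii) Let $J$ be a $\xi$-stable ideal on $U\times GL_n$, defined in degree $E$. If the zero set of $J$ meets $P$, it contains $P$.*

*(iii) If $(x,\tau,y)\in V$ and $(x,Y),(x_1,Y_1)\in P$, then $(x_1,\tau,Y_1Y^{-1}y)\in V$.*

**Proof.** Start with $E=h$, $P=U\times GL_n$ and $V=\mathbf A^{n+2}$. Suppose that $P$ contains a smaller irreducible closed invariant set of degree at most $E^K$, or that $V$ contains a smaller irreducible closed set of degree at most $E^K$ containing $\Gamma$. Replace $P$ or $V$ by that set, replace $E$ by $E^K$, and repeat.

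Each step lowers $\dim P+\dim V$, which starts at $n^2+n+3$ and is always at least $2$. The process stops after at most $n^2+n+1$ steps, and then $E^K\le h^\kappa<p$.

If (i) failed for $Q$, a component of $V\cap\{Q=0\}$ containing $\Gamma$ would allow another step. For (ii), apply Lemma 1 to $J+I(P)$. A component of its zero set is invariant and has degree at most $E^N\le E^K$, so it equals $P$.

Next, $V$ is invariant where $\Delta\ne0$. Indeed, if $Q\in I(V)$ has degree at most $E$, then $\Delta\xi Q$ has degree at most $2E$ and vanishes on $\Gamma$. By (i), it vanishes on $V$. Such polynomials $Q$ generate $I(V)$ at a general point of $V$, and $I(V)$ is prime. Hence $I(V)$ is stable.

To prove (iii), put $v=Y^{-1}y$. The map $(x_1,Y_1)\mapsto(x_1,\tau,Y_1v)$ has degree at most $1$ and is compatible with the two derivations $\xi$. The pullback of $I(V)$ thus generates a stable ideal defined in degree $E$. Its zero set contains $(x,Y)$, and so contains $P$ by (ii). ∎

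We fix $E$, $P$ and $V$, and put

$$H=\{b\in GL_n(k):\ Pb=P\}.$$

If $(x,Y)$ and $(x,Y_1)$ lie in $P$, then $PY^{-1}Y_1$ meets $P$, and equals $P$ by Lemma 2(ii). Thus every nonempty fiber of $P\to U$ is a coset $YH$. In particular, $H$ is a closed subgroup; we give it the reduced structure. A fiber is a hyperplane section of $P$, so $H$ has at most $E$ connected components.

**Lemma 3.** *Let $U_1\supset U$ be open in $\mathbf A^1$, and let $S$ be a matrix of regular functions on $U_1$. Suppose that $P$ is invariant under the derivation given by $\eta z=1$, $\eta Y=SY$. Then the closure $P_1$ of $P$ in $U_1\times GL_n$ is an $H$-torsor over $U_1$. In particular, $P$ is an $H$-torsor over $U$.*

**Proof.** We first show that $P_1\to U_1$ is surjective. Let $m=\dim P$, and let $\widehat P\subset U_1\times\mathbf A^1\times\mathbf A^{n^2}$ be the closure of

$$\{(x,s,sY):\ (x,Y)\in P,\ s\in k\}.$$

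It is irreducible of dimension $m+1$. Its degree is at most $2^NE\le E^{N+1}$, by Bézout's inequality. Put $\eta s=0$. Then $\widehat P$ is invariant, since its ideal is the kernel of a homomorphism to $k[P][s]$ commuting with $\eta$.

Since $\eta\det Y=(\operatorname{tr}S)\det Y$, the ideal $I(\widehat P)+(s\det Y)$ is stable. It is defined in degree $E^{N+1}$, and $E^{N(N+1)}\le E^K<p$. The components of its zero set have dimension $m$, and $z$ is nonconstant on them by Lemma 1. Their fibers over $U_1$ therefore have dimension at most $m-1$.

On the other hand, $\widehat P$ contains $U_1\times\{0\}\times\{0\}$. Hence all its fibers are nonempty, of dimension $m$. Each fiber thus contains a point $(x,s,Y)$ with $s\det Y\ne0$, and then $(x,Y/s)\in P_1$.

Next we show that $P_1$ is smooth. Its singular locus is a proper closed subset stable under $H$. Since $H$ is transitive on the fibers over $U$, this locus lies over a finite subset of $U_1$.

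Let $c$ be the codimension of $P_1$. Consider the ideal generated by $I(P_1)$ and the coefficients of all forms $df_1\wedge\cdots\wedge df_c$ with $f_i\in I(P_1)$. Its zero set is the singular locus. The Lie derivative along $\eta$ of such a form is a sum of forms of the same kind, so the ideal is stable. By Proposition 1(i), it is defined in degree $NE\le E^{N+1}$. By Lemma 1, its zero set has no component on which $z$ is constant. Hence the singular locus is empty.

As $\eta$ is tangent to $P_1$ and $\eta z=1$, the map $P_1\to U_1$ is smooth. Consequently $P_1\times_{U_1}P_1$ is reduced, and its part over $U$ is dense. The matrix $Y^{-1}Y_1$ belongs to $H$ on that part, hence everywhere. This gives an inverse to the action map $P_1\times H\to P_1\times_{U_1}P_1$. ∎

**Lemma 4.** *Let $\nu=\dim V$. Then $\nu\ge2$. Let $W\subset V$ be a closed set whose components have dimension $\nu-2$ and total degree at most $E^2$. Then there are at most $p/E^2$ points $x\in U(k)$ with $\gamma(x)\in W$.*

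**Proof.** The curve $\Gamma$ meets the hyperplane $t=z$ in exactly $p>E$ points. Hence $V\ne\Gamma$, and $\nu\ge2$.

Put $B=E^{N^2+5N}$ and $M=E^3B$. Since $K=(N+3)^2$, we have $B\le E^{K-1}$ and $M<p$. Choose $\nu$ coordinates that are algebraically independent on $V$. The polynomials $Q$ of degree at most $B$ in these coordinates form a space of dimension

$$\binom{B+\nu}{\nu}>\frac{B^\nu}{\nu!}\ge E^{5N}B^{\nu-1},$$

because $\nu!\le E^{N^2}$. We impose the linear conditions

$$(\Delta\xi)^jQ\,\big|_W=0,\qquad 0\le j<M. \tag{3}$$

The polynomial in (3) has degree at most $B+hj<E^5B$. By Proposition 1(iv), the number of independent conditions is at most

$$M\cdot E^2\cdot(E^5B)^{\nu-2}=E^{5\nu-5}B^{\nu-1}.$$

As $\nu\le N$, there is a solution $Q\ne0$. It does not vanish identically on $V$, so $\Phi=Q\circ\gamma$ is nonzero by Lemma 2(i). The degree of $\Phi$ is at most $hpB$.

If $x\in U(k)$ and $\gamma(x)\in W$, then (3) shows that all derivatives of $\Phi$ of order less than $M$ vanish at $x$. Since $M<p$, this zero has multiplicity at least $M$. The number of such points is at most $hpB/M\le p/E^2$. ∎

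**Proof of Theorem 1.** Since $\deg\Delta<p$, there is a point $o\in U(\mathbf F_p)$. By Lemma 3, we can replace $P$ by a right translate containing $(o,\mathrm{Id})$. This preserves the properties in Lemma 2 and conjugates $H$. Every Galois conjugate of $P$ over $\mathbf F_p$ is invariant, has the same degree, and contains $(o,\mathrm{Id})$. By Lemma 2(ii), it equals $P$. Thus $P$, its fiber $H$ over $o$, and the identity component $H^0$ are defined over $\mathbf F_p$. Put

$$C=P/H^0,\qquad G=H/H^0.$$

By Lemma 3 and the irreducibility of $P$, this is a covering. Moreover $|G|\le E\le h^{\kappa/8}$.

Let $\Sigma=V\cap\{t=z\}$. Its components have dimension $\nu-1$ and total degree at most $E$. Let $W$ be the union of the sets $\Sigma_i\cap\{F=0\}$, over those components $\Sigma_i$ on which $F$ does not vanish identically. Then $W$ satisfies the hypotheses of Lemma 4.

For $\sigma\in G$, let $T_\sigma\subset P\times P$ consist of the pairs $((x,Y),(x_1,Y_1))$ whose images $c,c_1\in C$ satisfy $\mathrm{Fr}\,c=c_1\sigma$. This equation defines a copy of $C$ in $C\times C$, and $T_\sigma$ is a torsor over it under the connected group $H^0\times H^0$. Hence $T_\sigma$ is irreducible.

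On $T_\sigma$ we have $x_1=x^p$. By Lemma 2(iii), applied to the point $\gamma(x)$, the formula

$$\rho_\sigma=\big(x_1,\ x^p,\ Y_1Y^{-1}g(x)\big) \tag{4}$$

defines a morphism $\rho_\sigma:T_\sigma\to\Sigma$.

Its image contains $\gamma(X_\sigma)$. Indeed, let $\mathrm{Fr}\,c=c\sigma$, and choose $(x,Y)\in P$ over $c$. The pair $((x,Y),(x,Y))$ belongs to $T_\sigma$ and is mapped to $\gamma(x)$.

Let $G_0$ be the set of $\sigma$ for which $F\circ\rho_\sigma$ is identically zero. For $\sigma\in G_0$, we get $X_\sigma\subset Z$.

For $\sigma\notin G_0$, the irreducible set $\rho_\sigma(T_\sigma)$ lies in a component of $\Sigma$, and $F$ does not vanish identically on that component. Hence $\gamma(X_\sigma\cap Z)\subset W$. Let $Z_0$ be the union of the sets $X_\sigma\cap Z$ with $\sigma\notin G_0$. By Lemma 4,

$$|Z_0|\le p/E^2\le p/(h|G|).\qquad∎$$

**Definition 3.** A point $a\in k$ is *unipotent* for (1) if $\Delta^{-1}A$ has at most a simple pole at $a$ and its residue there is nilpotent.

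**Theorem 2.** *The covering constructed in Theorem 1 is unramified over every unipotent point.*

**Proof.** Let $a\notin U$ be unipotent, with residue $R$, and let $U_1=U\cup\{a\}$. The derivation $\zeta=(z-a)\xi$ is regular on $U_1\times GL_n$. For $j\ge1$ we have $\zeta^jz=z-a$ and $\zeta^jY=A_jY$, where

$$A_1=(z-a)\Delta^{-1}A,\qquad A_{j+1}=(z-a)A_j'+A_jA_1.$$

Thus $A_j(a)=R^j$, and $A_p(a)=0$ because $p>n$.

In characteristic $p$, the operator $\zeta^p$ is again a derivation, and it preserves $I(P)$. Hence $\eta=(z-a)^{-1}\zeta^p$ satisfies the hypotheses of Lemma 3. The quotient $P_1/H^0$ is an étale covering of $U_1$ extending $C$. ∎

**Theorem 3.** *Under the hypotheses of Theorem 1, suppose that one of the following holds:*

*(i) every point of $k$ is unipotent;*

*(ii) $F$ is a linear form in $y$, and the residue at some unipotent point is a single Jordan block.*

*Then either $Z=U(\mathbf F_p)$ or $|Z|\le p/h$.*

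**Proof.** In case (i), the covering can ramify only at infinity. It is tame, since $|G|<p$. The Riemann–Hurwitz formula gives $-2\le-2|G|+(|G|-1)$. So $G$ is trivial, and the claim follows from (2).

In case (ii), let $a$ be the given point and $R$ the residue. The vector field $\zeta=(z-a)\xi$ is tangent to the torsor $P_1$ over $U\cup\{a\}$. At a point $(a,Y_0)\in P_1$ it is vertical and equals $RY_0$. Hence $Y_0^{-1}RY_0$ belongs to the Lie algebra of $H^0$.

A single Jordan block has only one invariant subspace of each dimension. Therefore $k^n$ has at most one $H^0$-stable subspace of each dimension. The group $H$ permutes these subspaces, so it preserves each of them.

Suppose that $G_0$ contains some $\sigma$. Fix $(x,Y)\in P$, and let $\Lambda$ be the span of $H^0Y^{-1}g(x)$. The matrices $Y_1$ paired with $(x,Y)$ in $T_\sigma$ form a coset of $H^0$. By (4) and linearity, $F(x^p,Y_1\Lambda)=0$ for these matrices. Since $\Lambda$ is stable under $H$, the same holds for all $Y_1$ in the fiber of $P$ over $x^p$. Hence $G_0=G$.

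Thus $G_0$ is empty or equals $G$, and the claim again follows from (2). ∎

**Theorem 4.** *Let $r,s\ge0$ be integers with $r+s\ge1$. There is $\delta>0$ such that, for all large $p$, the polynomial*

$$f(z)=\sum_{j=1}^{p-1}\frac{z^j}{(j!)^r\,j^s}$$

*takes each value at most $p^{1-\delta}$ times on $\mathbf F_p$. This includes the truncated polylogarithms ($r=0$) and polyexponentials ($r=1$).*

**Proof.** We have

$$\theta^sf=\frac{z-z^p}{1-z}\quad(r=0),\qquad\qquad \theta^{r+s}f=z+z\,\theta^sf-(-1)^rz^p\quad(r\ge1),$$

the second identity by Wilson's theorem. Hence $g=(1,z^p,f,\theta f,\ldots,\theta^{r+s-1}f)$ satisfies a system (1) with $\Delta=z(1-z)$. Its finite poles are simple. The residues are strictly triangular when the first two coordinates are placed last. So Theorem 3(i) applies to $f-c$, for any $c\in\mathbf F_p$.

Suppose that $f-c$ vanishes at $2,\ldots,p-1$. Then it is the product of $1+z+\cdots+z^{p-2}$ and a polynomial of degree at most $1$, so its coefficients of $z$ and $z^2$ are equal. These coefficients are $1$ and $2^{-r-s}$, which differ for large $p$.

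Thus $f-c$ has at most $p/h+2$ roots in $\mathbf F_p$. Take $h=\lfloor p^{1/(2\kappa)}\rfloor$ and $\delta=1/(3\kappa)$. ∎

**Theorem 5.** *(i) There is an absolute constant $\delta>0$ such that, for all large $p$ and all $1\le\ell<p/2$, the Hermite, Laguerre and Legendre polynomials of degree $\ell$ take each value at most $p^{1-\delta}$ times on $\mathbf F_p$.*

*(ii) For each $n$ there is $\delta>0$ such that, for all large $p$ and all $a_1,\ldots,a_n\in\mathbf F_p$, the polynomial*

$$f(z)=\sum_{j=0}^{p-1}\frac{(a_1)_j\cdots(a_n)_j}{(j!)^n}\,z^j$$

*has at most $p^{1-\delta}$ roots in $\mathbf F_p$. Here $(a)_j=a(a+1)\cdots(a+j-1)$.*

**Proof.** (i) The three polynomials are the first components of polynomial solutions of the systems

$$\begin{aligned}
g_1'&=g_2, & g_2'&=2zg_2-2\ell g_1;\\
g_1'&=g_2/z, & g_2'&=g_2-\ell g_1;\\
g_1'&=g_2/(1-z^2), & g_2'&=-\ell(\ell+1)g_1.
\end{aligned}$$

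Every point of $k$ is unipotent for each of them. Modulo $p$, the polynomial $g_1-c$ has degree exactly $\ell<p-2$, so it cannot vanish on all of $U(\mathbf F_p)$. Apply Theorem 3(i), with $h$ and $\delta$ as in Theorem 4.

(ii) Since $(a)_p=0$ for every $a\in\mathbf F_p$, we have

$$\theta^nf=z(\theta+a_1)\cdots(\theta+a_n)f.$$

The column $(f,\theta f,\ldots,\theta^{n-1}f)$ satisfies a system with $\Delta=z(1-z)$, whose residue at $0$ is a nilpotent Jordan block. By Theorem 3(ii), it remains to exclude that $f$ vanishes at $2,\ldots,p-1$.

In that case $\deg f\ge p-2$, so each $a_i$ is $1$ or $2$. The coefficients of $f$ are then $(j+1)^r$ for some $0\le r\le n$. As in Theorem 4, the coefficients of $z$ and $z^2$ must agree, so $r=0$ if $p>3^n$. But then $f=(1-z)^{p-1}$, which does not vanish at $2$. ∎

**Remark.** The exponents obtained here are explicit but very small. They do not improve the bound $O(p^{2/3})$ of [7, 12], or the power savings already known for Bessel functions and sparse polynomials. What is new is that (2) holds for every system (1), uniformly in its coefficients.

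**References.**

[1] J. Bi, Q. Cheng and J. M. Rojas, Sublinear root detection and new hardness results for sparse polynomials over finite fields, *SIAM J. Comput.* 45 (2016).

[2] M. Chardin, Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique, *Bull. Soc. Math. France* 117 (1989).

[3] P. Corvaja and U. Zannier, Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields, *J. Eur. Math. Soc.* 15 (2013).

[4] W. Fulton, *Intersection Theory*, Springer, 1984.

[5] A. Ghosh and K. Ward, The number of roots of polynomials of large degree in a prime field, arXiv:1210.1893.

[6] A. Ghosh and K. Ward, Counting roots of truncated hypergeometric series over finite fields, arXiv:1601.06765.

[7] D. R. Heath-Brown, An estimate for Heilbronn's exponential sum, in *Analytic Number Theory*, vol. 2, Birkhäuser, 1996.

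[8] J. Heintz, Definability and fast quantifier elimination in algebraically closed fields, *Theoret. Comput. Sci.* 24 (1983).

[9] E. Hrushovski, Computing the Galois group of a linear differential equation, *Banach Center Publ.* 58 (2002).

[10] N. M. Katz, Nilpotent connections and the monodromy theorem: applications of a result of Turrittin, *Publ. Math. IHÉS* 39 (1970).

[11] Z. Kelley, Roots of sparse polynomials over a finite field, *LMS J. Comput. Math.* 19 (2016).

[12] D. A. Mit'kin, Stepanov method of the estimation of the number of roots of some equations, *Math. Notes* 51 (1992).

[13] D. Mumford, Varieties defined by quadratic equations, in *Questions on Algebraic Varieties*, Cremonese, 1970.

[14] M. van der Put and M. F. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[15] S. A. Stepanov, On the number of points of a hyperelliptic curve over a finite prime field, *Izv. Akad. Nauk SSSR Ser. Mat.* 33 (1969).
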